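\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\up}{\operatorname{up}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\sm}{2^{O(\sqrt{k}\log k)}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Dynamic $k$-Path Is Almost as Easy as Static $k$-Path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finding a simple path on $k$ vertices is a basic parameterized problem. In undirected graphs that change by edge insertions and deletions, the best known update times are $2^{O(k^2)}$ and $2^{O(k)}\log n$, both amortized.

We show that \emph{every} static algorithm with runtime $T(k)n^{O(1)}$ yields a fully dynamic algorithm with \emph{worst case} update time $T(k)\cdot\sm$, independent of $n$. This is optimal up to the second factor. It gives deterministic updates in time $2^{k+O(\sqrt k\log^2k)}$ and randomized updates in time $O(1.66^k)$, and any subexponential static algorithm gives subexponential updates. As a by-product, {\sc $k$-Path} has a Turing kernel of size $\sm$ on general graphs.
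\end{abstract}

\section{Introduction}
A dynamic algorithm maintains the answer to a problem while the input undergoes small changes. It always yields a static algorithm, since a graph can be built one edge at a time. For a parameterized problem, the best one can hope for is therefore an update time that does not depend on the size of the input, and that depends on the parameter no worse than the static runtime does.

Alman, Mnich and Vassilevska Williams~\cite{AMV} made a systematic study of dynamic parameterized problems. Their main theorem gives dynamic algorithms for a list of $\mathsf{NP}$-hard problems. One of its two headline results concerns {\sc Undirected $k$-Path}, where the dynamic bounds have stayed far from the static ones. We address three questions about this problem:
\begin{itemize}
\item Can the update time be both single-exponential in $k$ and independent of $n$?
\item Can such a bound hold for every update, with no promise on the graph?
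\item Can the dependence on $k$ match that of the best static algorithm, whatever it turns out to be?
\end{itemize}

\subsection{Prior Work}
Alman et al.~\cite{AMV} combine color-coding with dynamic connectivity. Their update time is $k!2^{O(k)}\cdot DC(n)$, where $DC(n)$ is the polylogarithmic cost of a connectivity update, and their query time is $k!2^{O(k)}\log n$.

Chen et al.~\cite{Chen} removed the dependence on $n$. Improving on Dvo\v{r}\'ak, Kupec and T\r{u}ma~\cite{DKT}, they maintain an optimal treedepth decomposition, and obtain amortized update time $2^{O(k^2)}$ for {\sc $k$-Path}. Korhonen's dynamic treewidth data structure~\cite{K25} gives the incomparable amortized bound $2^{O(k)}\log n$. To our knowledge these are the best previous bounds. Both handle arbitrary graphs by postponing insertions, a technique of Eppstein et al.~\cite{EGIS} that only gives amortized guarantees. Dadush et al.~\cite{Detours} recently treated long paths with prescribed ends, for which a logarithmic dependence on $n$ is necessary.

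\subsection{Our Contributions}
\textbf{Algorithmic Results.}
We answer the first two questions affirmatively, and the third up to a subexponential factor.

\begin{theorem}\label{main}
Suppose that a static algorithm $\mathcal A$ decides {\sc Undirected $k$-Path} on $N$-vertex graphs in time $T(k)N^{O(1)}$. Then there is a data structure for an initially edgeless $n$-vertex graph under arbitrary edge insertions and deletions, with $O(n)$ initialization time and
\[T(k)\cdot\sm\]
worst case update time. It reports in $O(1)$ time whether there is a path on $k$ vertices, and returns one in $O(k)$ time.
\begin{itemize}
\item If $\mathcal A$ is deterministic, so is the data structure.
\item If $\mathcal A$ errs with probability at most $1/3$, then for any fixed $c$ each update fails with probability at most $n^{-c}$, even against an adaptive adversary. The guarantees hold as long as no update has failed.
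\end{itemize}
\end{theorem}

The static algorithms listed in Section~\ref{related} give the following bounds.

\begin{corollary}\label{numbers}
{\sc Undirected $k$-Path} can be maintained with worst case update time $2^{k+O(\sqrt k\log^2k)}$ deterministically, and $O(1.66^k)$ with randomization.
\end{corollary}

The proof also gives a static consequence.

\begin{corollary}\label{turing}
{\sc Undirected $k$-Path} can be solved in polynomial time with an oracle that solves it, for the same $k$, on graphs with $\sm$ vertices.
\end{corollary}

\head{Discussion of the Algorithmic Results.}
A data structure with polynomial initialization time and (even amortized) update and query time $u(k)$ solves the static problem in time $u(k)n^{O(1)}$. So Theorem~\ref{main} is optimal up to the factor $\sm$, without any hardness hypothesis. In particular, the infimum of the achievable bases of the exponential is the same for the static and the dynamic problem.

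A very recent preprint~\cite{After} announces subexponential parameterized algorithms for the static problem. We have not verified it and do not rely on it. By Theorem~\ref{main}, any $2^{o(k)}n^{O(1)}$ algorithm gives worst case update time $2^{o(k)}$, under the same assumptions as that algorithm.

We do not achieve an overhead polynomial in $k$; see Section~\ref{conclusion}. We also make no claim about the other problems in the main theorem of~\cite{AMV}.

\section{Overview of the Algorithmic Techniques}
\textbf{Dynamic minimal triangulations.}
As in~\cite{DKT,Chen}, we keep an elimination forest and rebuild a small part of it near the roots after each update. Unlike those papers, we do not optimize its depth. We only keep a chordal supergraph that is inclusion-minimal and has cliques of size $O(k)$. We prove that, in a graph without long paths, these two properties force depth $\sm$. We then show that both can be restored by changing only $\sm$ vertices. The clique bound is restored with the splitting operation from the theory of lean tree decompositions~\cite{Thomas,BD}, which was used algorithmically by Korhonen~\cite{K21}.

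\head{Dynamic kernels.}
Each subtree of the forest stores $\sm$ vertices that can stand in for the whole subtree in any $k$-path. We start from two ideas of Jansen, Pilipczuk and Wrochna~\cite{JPW}: pack paths so that each piece of a solution must hit a marked set, and mark one witness for each way in which a few pieces can cross a region. We repeat the packing for $\sqrt k$ rounds. A solution has only $k$ vertices, so in some round it has at most $\sqrt k$ unmarked pieces, and then there are few patterns to consider. Every test is an ordinary {\sc $k$-Path} instance with the same $k$, which is why $\mathcal A$ can be a black box.

\head{From the promise model to the full model.}
Instead of postponing insertions, we keep a maximal family of edge-disjoint $k$-paths, much as one keeps a maximal matching for {\sc Vertex Cover}. This costs only a factor $k^2$, in the worst case.

\section{Related Work}\label{related}
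We use two static algorithms, and only to derive Corollary~\ref{numbers}. Nederlof~\cite{Ned} solves {\sc $k$-Path} deterministically in time $2^{k+O(\sqrt k\log^2k)}n^{O(1)}$. Bj\"orklund et al.~\cite{BHKK} solve the undirected problem with bounded error in time $1.657^kn^{O(1)}$.

The problem has no polynomial kernel unless $\mathsf{NP}\subseteq\mathsf{coNP}/poly$~\cite{BDFH}. Polynomial Turing kernels are known for graphs that exclude a topological minor~\cite{JPW}. The preprint~\cite{After} also uses a structural decomposition of general undirected graphs, for the static problem.

\section{Formalizations}
\textbf{Conventions.}
A \emph{$k$-path} is a simple path on $k$ vertices. We fix $k\ge3$ and put
\[\ell=2k,\qquad w=4\ell.\]
A quantity is \emph{small} if it is at most $\sm$. A polynomial in small quantities is small. We write $N(C)$ for the set of vertices outside $C$ with a neighbor in $C$, and $N[C]=C\cup N(C)$.

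We work on a word-RAM whose words hold vertex names and addresses. To locate an edge that is to be deleted we use a lazily initialized $n\times n$ table, or a pointer returned when the edge was inserted. Apart from this table and the workspace of $\mathcal A$, our data structure uses $\sm n+O(m)$ words, where $m$ is the number of edges.

\head{Triangulations.}
A \emph{triangulation} of $G$ is a chordal supergraph $H$ on the same vertices. The edges of $H$ not in $G$ are \emph{fill edges}. We call $H$ \emph{minimal} if no proper subgraph of it is a triangulation of $G$. An \emph{elimination orientation} is an acyclic orientation in which the out-neighborhood $\up(x)$ of every vertex $x$ is a clique. The following facts are standard; for (b) see~\cite{RTL}.

\begin{proposition}\label{facts}
\begin{itemize}
\item[(a)] A graph is chordal if and only if it has an elimination orientation, and one can be found in polynomial time. Gluing two chordal graphs along a clique gives a chordal graph.
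\item[(b)] For an edge $ab$ of a chordal graph $H$, the graph $H-ab$ is chordal if and only if the common neighbors of $a$ and $b$ form a clique. Call such a fill edge \emph{removable}. A triangulation is minimal if and only if it has no removable edge.
\item[(c)] In a tree decomposition every clique lies in a bag. Turning all bags into cliques gives a chordal graph with the same tree decomposition.
\end{itemize}
\end{proposition}

In an elimination orientation, the \emph{lowest} vertex of a clique is the one with an arc to all the others. Taking the lowest vertex of $\up(x)$ as the parent $p(x)$ of $x$ defines the \emph{elimination forest}. We have
\begin{equation}\label{nest}
\up(x)\subseteq\up(p(x))\cup\{p(x)\},
\end{equation}
so $\up(x)$ consists of ancestors of $x$. Let $C_x$ be the set of descendants of $x$, including $x$. It is connected in $H$, and $N_H(C_x)=\up(x)$ by~\eqref{nest}. A \emph{prefix} is a vertex set closed under taking ancestors. The next lemma is well known (cf.~\cite{PS}).

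\begin{lemma}\label{components}
Let $H$ be a minimal triangulation of $G$ and let $Q$ be a clique of $H$. Then $G-Q$ and $H-Q$ have the same components, with the same neighborhoods. In particular, $C_x$ is connected in $G$ and $N_G(C_x)=\up(x)$.
\end{lemma}
\begin{proof}
For each component $D$ of $G-Q$, glue $H[N_G[D]]$ to $H[Q]$ along the clique $N_G(D)$. The result is a triangulation of $G$ contained in $H$, so it equals $H$.
\end{proof}

\section{Triangulations of Graphs without Long Paths}
Throughout this section $G$ has no $\ell$-path.

\subsection{Bounding the depth}
For a $2$-connected graph $B$, define
\[\rk(B)=\min_Z\max_{B'}\bigl(1+\rk(B')\bigr).\]
Here $Z$ ranges over the non-empty sets of fewer than $\ell$ vertices, $B'$ ranges over the $2$-connected subgraphs of $B-Z$, and an empty maximum is $0$. A single edge has rank $-1$. This is a coarse variant of $2$-treedepth~\cite{Ladder}.

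\begin{lemma}\label{rank}
Every $2$-connected subgraph $B$ of $G$ has rank less than $\sqrt{2\ell}$.
\end{lemma}
\begin{proof}
We prove two statements by induction on $t$, for all $2$-connected $B\subseteq G$ of rank at least $t$. Both are trivial for $t=0$.

\emph{Any two distinct vertices $a,b$ are joined in $B$ by a path with at least $2t+1$ edges.} The graph $B-\{a,b\}$ contains a $2$-connected $B'$ of rank at least $t-1$. Menger's theorem gives two disjoint paths from $\{a,b\}$ to $B'$ that meet $B'$ only in their last vertices. Join these inside $B'$ by a path with at least $2t-1$ edges.

\emph{Every vertex $a$ starts a path in $B$ with at least $t^2/2$ edges.} Apply the first statement to $a$ and a neighbor of $a$. This gives a cycle $O$ through $a$ with at least $2t+2$ vertices. It has fewer than $\ell$ vertices, so $B-V(O)$ contains a $2$-connected $B'$ of rank at least $t-1$. Take a shortest path in the connected graph $B-a$ from $O-a$ to $B'$, and let $b$ be its first vertex. Go from $a$ to $b$ the longer way around $O$, follow the path to $B'$, and continue inside $B'$ by induction. This uses at least $t+2+(t-1)^2/2\ge t^2/2$ edges.

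Since $G$ has no $\ell$-path, $t^2/2<\ell$.
\end{proof}

\begin{lemma}\label{nested}
Let $C_1\supsetneq\dots\supsetneq C_N$ be non-empty connected vertex sets of $G$, and let $S_j=N(C_j)$. Suppose that for each $j$ we have $|S_j|<w$, and $G-S_j$ has a component $A_j\ne C_j$ with $N(A_j)=S_j$. Then $N$ is small.
\end{lemma}
\begin{proof}
Let $\sigma_j(z)$ be $2$ if $z\in C_j$, $1$ if $z\in S_j$, and $0$ otherwise. This is non-increasing in $j$. For an interval $I=[p,q]$ of indices, let $\Sigma_I=\bigcup_{j\in I}S_j$, and let $G_I$ be the subgraph induced by the vertices $z$ with $\sigma_p(z)>\sigma_q(z)$. By connectivity, each set $C_j\setminus C_{j+1}$ meets $S_{j+1}$. Hence $N\le|\Sigma_{[1,N]}|+1$.

\medskip\noindent
\emph{Claim. Apart from at most $2w$ vertices, $\Sigma_I$ is covered by at most $2w\ell$ blocks of $G_I$.} (Blocks include bridges.)

This is clear if $p=q$. Otherwise fix $r\in C_p\setminus C_{p+1}$ and let $X=S_p\cup S_q\cup\{r\}$. Consider $x\in S_j\setminus X$ with $p<j<q$. Then $\sigma_p(x)=2$ and $\sigma_q(x)=0$. We find two paths in $G_I$ from $x$ to $X$ that share only $x$.

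The first is a shortest path in $G[C_j\cup\{x\}]$ from $x$ to $N[C_q]$. It ends in $S_q$, and all its vertices have $\sigma_p=2>\sigma_q$.

The second avoids $C_j$. If $A_j\not\subseteq C_p$, take a shortest path in $G[A_j\cup\{x\}]$ from $x$ to a vertex outside $C_p$. It ends in $S_p$, and all its vertices have $\sigma_p\ge1$ and $\sigma_q=0$. If $A_j\subseteq C_p$, walk inside $C_p$ from $r$ towards $C_j$ until the first vertex of $S_j$, and then through $A_j$ to $x$. This walk stays in $C_p\setminus C_j\subseteq V(G_I)$, and contains a path from $x$ to $r$.

So $x$ lies on a path of $G_I$ between two vertices of $X$. Two paths with the same ends use edges of the same blocks. In a spanning forest of $G_I$, the paths between vertices of $X$ have at most $|X|\ell\le2w\ell$ edges in total. The claim follows.

\medskip
Let $f(t)$ be the least integer, at least $2$, that bounds $|\Sigma_I\cap V(B)|$ for all intervals $I$ and all blocks $B$ of $G_I$ of rank at most $t$. Then $f(-1)=2$. Let $B$ be a block of $G_I$ of rank $t\ge0$, and let $Z$ attain the minimum in the definition of its rank. Split $I$ into at most $2\ell$ intervals $J$ on each of which $\sigma_j(z)$ is constant for every $z\in Z$. Then $G_J$ is a subgraph of $G_I-Z$. A block of $G_J$ either shares at most one vertex with $B$, or is contained in $B-Z$ and so has rank at most $t-1$. Applying the claim to each $J$ gives
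\[f(t)\le2\ell\bigl(2w+2w\ell f(t-1)\bigr)\le8w\ell^2f(t-1).\]
Now Lemma~\ref{rank} and the claim for $I=[1,N]$ give $N\le(w\ell)^{O(\sqrt\ell)}$.
\end{proof}

\begin{lemma}\label{depth}
There is a small number $h$ with the following property. If $H$ is a minimal triangulation of $G$ with cliques of size at most $w$, then in every elimination forest of $H$ each root-to-leaf path has at most $h$ vertices.
\end{lemma}
\begin{proof}
Let $x_1,x_2,\dots$ be such a path. Call $j\ge2$ \emph{narrow} if the inclusion~\eqref{nest} is strict for $x_j$. At any other index $j\ge2$ the size of $\up(x_j)$ grows by one, so among any $w$ consecutive such indices one is narrow. For narrow $j$, take a vertex of the clique $\up(x_{j-1})\cup\{x_{j-1}\}$ outside $\up(x_j)$. Its component in $H-\up(x_j)$ differs from $C_{x_j}$ and has neighborhood $\up(x_j)$. By Lemma~\ref{components} the same holds in $G$. So Lemma~\ref{nested} applies to the sets $C_{x_j}$ with $j$ narrow.
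\end{proof}

\subsection{Dynamically maintaining the triangulation}
\begin{theorem}\label{structure}
Let $G$ be an initially edgeless dynamic graph that is promised never to contain an $\ell$-path. A minimal triangulation of $G$ with cliques of size at most $w$, and an elimination orientation of it, can be maintained deterministically in small worst case update time. Each update returns a small set $U$ that contains the ends of the updated edge and is a prefix both before and after the update. For $y\notin U$, the sets $\up(y)$ and $C_y$ do not change.
\end{theorem}

The rest of this section proves Theorem~\ref{structure}. We store:
\begin{itemize}
\item for each $x$, the set $\up(x)$, recording which of the edges to it are fill edges;
\item for each clique $Q$ with $1\le|Q|\le3$, a doubly linked list $L(Q)$ of all $y$ with $Q\subseteq\up(y)$;
\item for each $x$ and $z\in\up(x)$, a path $\pi(x,z)$ from $x$ to $z$ in $G[C_x\cup\{z\}]$.
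\end{itemize}
Empty lists are not stored. The pointer to $L(Q)$ is kept at the lowest vertex of $Q$, which holds at most $w^2$ such pointers. Each vertex knows its positions in the lists.

Suppose that the edge $uv$ is inserted or deleted. Let $G_0$ and $H_0$ be the old graph and triangulation, and let $G$ be the new graph. Until the last step, the stored data and the word ``prefix'' refer to the old forest.

\head{Torsos.}
Let $U$ be a prefix containing $u$ and $v$. The \emph{torso} $G\langle U\rangle$ has vertex set $U$, and $ab$ is an edge of it if $ab\in E(G)$ or $L(\{a,b\})\not\subseteq U$. It can be built in time polynomial in $|U|$ and $k$, by reading at most $|U|+1$ entries of each list. The components of $G-U$ are the maximal sets $C_y$ with $y\notin U$. So by Lemma~\ref{components}, $ab$ is a torso edge exactly when $G$ has an $a$--$b$ path with no inner vertex in $U$. We use torsos in two ways.

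First, we can answer \emph{path queries} in small time: given a small set $Y$ and vertices $a,b\notin Y$, find an $a$--$b$ path in $G-Y$ if there is one. Take the least prefix containing $Y\cup\{a,b,u,v\}$ and search its torso, avoiding $Y$. Replace each edge $a'b'\notin E(G)$ of the path found by $\pi(y,a')\cup\pi(y,b')$, for some $y\in L(\{a',b'\})$ outside the prefix. Shorten the resulting walk to a path.

Second, let $H'$ be a triangulation of $G\langle U\rangle$. Its \emph{extension} is the graph that agrees with $H'$ on pairs inside $U$ and with $H_0$ on all other pairs. For $y\notin U$, the set $\up(y)$ is a clique of the extension. So any elimination orientation of $H'$, together with the old sets $\up(y)$ for $y\notin U$, is an elimination orientation of the extension. Hence the extension is a triangulation of $G$. If the cliques of $H'$ have size at most $w$, so do those of the extension.

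\head{Step 1: restoring the clique bound.}
We maintain a prefix $U\ni u,v$ and a tree decomposition of $G\langle U\rangle$ with bags of size at most $w+1$. A bag of size $w+1$ is \emph{oversized}. Initially $U$ is the least prefix containing $u$ and $v$. The bags are $\{x,u\}\cup\up(x)$ for $x\in U$, arranged as in the forest, whose at most two trees we join by an edge. So at most $2h$ bags are oversized.

We can add to $U$ a vertex $y$ with $\up(y)\subseteq U$ by attaching the bag $\{y\}\cup\up(y)$ to a bag that contains the torso clique $\up(y)$. This creates no oversized bag.

\begin{lemma}\label{split}
If $U$ is small and some bag is oversized, then in small time we can reduce the number of oversized bags, adding at most $\ell h$ vertices to $U$.
\end{lemma}
\begin{proof}
Let $B$ be an oversized bag. Call a component of a subgraph of $G$ \emph{heavy} if it contains more than half of $B$.

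\emph{Partitioning $B$.} We find a path $R$, possibly empty, such that $G-R$ has no heavy component. If $G$ has a heavy component, start $R$ at a vertex of $B$ in it. While $G-R$ has a heavy component, this component lies inside the previous one, and so contains a neighbor of the last vertex of $R$. Append such a neighbor to $R$. Path queries suffice both to group the vertices of $B$ into components and to find the neighbor. The process stops with $|V(R)|<\ell$.

Put the vertices of $B$ into a set $B_1$, one component of $G-R$ at a time, until $|B_1|\ge\ell$. Then $|B_1|<3\ell$, so $B_2=B\setminus B_1$ also has at least $\ell$ vertices. Every $B_1$--$B_2$ path meets $R$.

\emph{Finding a minimum separator.} We keep a family $\mathcal P$ of disjoint $B_1$--$B_2$ paths, initially empty. It always has fewer than $\ell$ members. Let $X=B\cup V(\mathcal P)$. Form $G'\subseteq G$ by adding to $G[X]$, for each pair $a,b\in X$, one $a$--$b$ path with no inner vertex in $X$, if there is one. If $G'$ has a larger family than $\mathcal P$, replace $\mathcal P$ by it and repeat. Otherwise Menger's theorem gives a set $Z$, consisting of one vertex from each path of $\mathcal P$, that meets all $B_1$--$B_2$ paths of $G'$. Since $Z\subseteq X$, a $B_1$--$B_2$ path in $G-Z$ could be rerouted into $G'-Z$. So $Z$ also meets all such paths of $G$.

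\emph{Splitting.} Add $Z$ and its ancestors to $U$. In the torso, $Z$ still separates $B_1$ from $B_2$, and $\mathcal P$ gives disjoint paths by skipping the vertices outside $U$. Compute sets $V_1,V_2$ with $V_1\cup V_2=U$, $V_1\cap V_2=Z$ and $B_i\subseteq V_i$, such that no torso edge joins $V_1\setminus Z$ to $V_2\setminus Z$.

Root the decomposition at $B$, and write $\beta(t)$ for the bag of a node $t$. Let $Z_t$ be the set of vertices of $Z\setminus\beta(t)$ that occur in a bag below $t$. For $i=1,2$, make a copy of the tree with bags
\[\beta_i(t)=(\beta(t)\cap V_i)\cup Z_t.\]
This is a tree decomposition of the part of the torso induced by $V_i$, and its root bag contains $Z$. Joining the two roots gives a tree decomposition of the torso.

For $z\in Z_t$, follow the path of $\mathcal P$ from $z$ to $B_2$. After $z$ it stays in $V_2\setminus V_1$. It must meet $\beta(t)$, because it leads from a bag below $t$ to the root bag. The paths are disjoint, so $|Z_t|\le|\beta(t)\setminus V_1|$, and hence $|\beta_1(t)|\le|\beta(t)|$. The same holds for $\beta_2(t)$. Moreover,
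\[|\beta_1(t)|+|\beta_2(t)|\le|\beta(t)|+2|Z|<2(w+1).\]
So only an oversized bag can have an oversized copy, and it has at most one. The copies of $B$ lie in $B_1\cup Z$ and $B_2\cup Z$, each of size at most $(w+1-\ell)+(\ell-1)=w$. Thus the number of oversized bags has dropped. Finally, we repeatedly merge any bag into a neighboring bag that contains it. This leaves at most $|U|$ bags.
\end{proof}

After at most $2h$ applications of Lemma~\ref{split}, we have a small prefix $U_1$ and no oversized bag. Turn the bags into cliques, and let $H_1$ be the extension of the resulting graph. It is a triangulation of $G$ with cliques of size at most $w$.

\head{Step 2: restoring minimality.}
Starting from $H=H_1$ and $U=U_1$, we delete removable edges from $H$ while there are any. We keep the invariant that $H$ is the extension of a triangulation of $G\langle U\rangle$, and we store only $H[U]$ explicitly.

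No edge with an end outside $U$ is removable. Indeed, such an edge is $yz$ with $y\notin U$ and $z\in\up(y)$. The common neighbors of $y$ and $z$ lie in $C_y\cup\up(y)$. On this set $H$ agrees with $H_0$, which was minimal.

So it suffices to test the fill edges $ab$ inside $U$. The common neighbors of $a$ and $b$ outside $U$ are the vertices of $L(\{a,b\})\setminus U$. If there are more than $w$ of them, then $ab$ is not removable. Otherwise we test it directly. If it is removable, we add these at most $w$ vertices to $U$, which remains a prefix by~\eqref{nest}. Now $ab$ is not a torso edge, and we delete it. The invariant is preserved.

By Proposition~\ref{facts}(b), the process ends with a minimal triangulation $H_2\subseteq H_1$ of $G$. Each deletion takes time polynomial in $|U|$ and $k$. The next lemma therefore shows that the total time and the final set $U$ are small.

\begin{lemma}\label{recourse}
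Step 2 deletes at most $(h|U_1|)^2$ edges.
\end{lemma}
\begin{proof}
Let $U^*$ consist of $U_1$ and its ancestors in an elimination forest of $H_2$. By Lemma~\ref{depth}, $|U^*|\le h|U_1|$. Let $H^*$ agree with $H_0$ on pairs inside $U^*$ and with $H_2$ on all other pairs. Recall that $H_2\subseteq H_1$, and that $H_1$ agrees with $H_0$ on all pairs not inside $U_1$. Hence $H^*\subseteq H_0$. Also $G_0\subseteq H^*$, since $u,v\in U^*$.

We show that $H^*$ is chordal. Let $D$ be a component of $H_2-U^*$. Its neighborhood $S$ in $H_2$ is a clique of $H_2$, and we claim that it is also a clique of $H_0$. Take distinct $a,b\in S$. If one of them is outside $U_1$, then $ab\in E(H_0)$ as just noted. Otherwise, observe that all edges of $H_2$ with an end in $D$ belong to $H_0$. So $D$ lies in a component $C_y$ of $H_0-U_1$, and $a,b\in\up(y)$ in the old orientation. Again $ab\in E(H_0)$. Thus $H^*$ arises from $H_0[U^*]$ by gluing on the chordal graphs $H_2[D\cup S]$ along cliques.

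Since $H_0$ is a minimal triangulation of $G_0$, we get $H^*=H_0$. So $H_2$, $H_0$ and $H_1$ agree on all pairs not inside $U^*$, and every deleted edge lies inside $U^*$.
\end{proof}

\head{Step 3: storing the result.}
Compute an elimination orientation of $H_2[U]$, and use it to reset $\up(x)$ for $x\in U$. The subtrees of vertices outside $U$ do not change, nor do the edges incident to them. Remove the vertices of $U$ from all lists. If $L(Q)$ is still non-empty, then $Q\subseteq\up(y)$ for some $y\notin U$, so $Q$ is still a clique. If also $Q\subseteq U$, move the pointer to $L(Q)$ to the new lowest vertex of $Q$. Then insert the vertices of $U$ into their new lists.

Finally, recompute $\pi(x,z)$ for $x\in U$, from the bottom up. If $xz\in E(G)$, take this edge. Otherwise Lemma~\ref{components} shows that $L(\{x,z\})$ contains some $y$, which is a proper descendant of $x$. Shorten $\pi(y,x)\cup\pi(y,z)$ to a path. This completes the proof of Theorem~\ref{structure}.\qed

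\section{Undirected $k$-Path}
\noindent\fbox{\begin{minipage}{.97\linewidth}
{\sc Undirected $k$-Path}\hfill Parameter: $k$\\[2pt]
\emph{Input:} An undirected graph $G$ and an integer $k$.\\
\emph{Task:} Find a $k$-path in $G$, or report that there is none.
\end{minipage}}

\medskip
In this section an \emph{oracle call} asks whether a given graph has a $k$-path.

\subsection{Contexts}
A \emph{context} for a set $C\subseteq V(G)$ is a graph $\Gamma$ with no vertex in $C$. Its vertices may be vertices of $G$ or new vertices, and its edges are arbitrary. For $A\subseteq C$, let $\Gamma+A$ be the graph obtained from $\Gamma$ by adding $A$ and all edges of $G$ from $A$ to $A\cup V(\Gamma)$. We say that $A$ \emph{completes} $\Gamma$ if $\Gamma+A$ has a $k$-path. An inclusion-minimal completing subset of $A$ has at most $k$ vertices, and $|A|+1$ oracle calls find one if it exists.

A set $K\subseteq C$ \emph{represents} $C$ if it completes every context for $C$ that $C$ completes. This property depends only on the edges of $G$ incident to $C$.

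An \emph{$s$-context} is a disjoint union of at most $s$ paths, with fewer than $k$ vertices in total, in which only ends of paths may be vertices of $G$. These vertices of $G$ are its \emph{attachments}. A \emph{simple context} is a $2$-context with at most one attachment on each path. The empty graph is a simple context. We identify contexts that differ only in the names of new vertices.

Let $P$ be a $k$-path in $\Gamma+C$, and let $D\subseteq C$. A \emph{segment} of $P$ in $D$ is a maximal subpath of $P$ with all its vertices in $D$. Delete $s\ge1$ such segments from $P$, and call the remainder $P'$. Replace every vertex of $P'$ by a new vertex, except for the neighbors on $P$ of the deleted segments. The result $\gamma$ is the \emph{trace} of these segments. It is an $(s+1)$-context with attachments in $N(D)$, and it is simple if $s=1$. The deleted segments complete $\gamma$. We will repeatedly use the following \emph{exchange rule}:
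\begin{quote}
If $A\subseteq C$ is disjoint from $P'$ and completes $\gamma$, then $P'+A$ contains a $k$-path.
\end{quote}
The rule holds because $\gamma+A$ is isomorphic to a subgraph of $P'+A$.

\subsection{Static Kernel}
\begin{lemma}\label{kernel}
Let $G$ be a graph with no $\ell$-path, whose vertices are partitioned into sets $W$ and $S$ with $|S|\le w$. One can compute a set $K\subseteq W$ that represents $W$ and has size $\sm$, regardless of $|W|$. This takes $\sm|W|^{O(1)}$ time and oracle calls, each on a graph with at most $|W|+k$ vertices.
\end{lemma}
\begin{proof}
Fix a depth-first search forest of $G[W]$. Its root-to-leaf paths have fewer than $\ell$ vertices. In this proof, ancestors are taken in this forest. Let $t=\lceil\sqrt k\,\rceil$. We build sets $\emptyset=Z_0\subseteq\dots\subseteq Z_t\subseteq W$, each closed under taking ancestors. Call the components of $G[W\setminus Z_i]$ the \emph{$i$-components}. Each of them is a subtree of the forest. Its neighbors are vertices of $S$ or ancestors of its root, so there are at most $w+\ell$ of them.

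\emph{Packing.} Given $Z_i$, consider every simple context whose attachments lie in $S\cup Z_i$, where we require that if two attachments lie in $Z_i$, then one is an ancestor of the other. There are $k^{O(1)}(|Z_i|+1)$ such contexts. For each of them, greedily choose pairwise disjoint minimal completing subsets of $W\setminus Z_i$. Stop when $k$ sets have been chosen or no further one exists. Obtain $Z_{i+1}$ by adding all chosen sets and their ancestors to $Z_i$. Then $|Z_t|\le k^{O(t)}$.

\emph{Witnesses.} Consider every $i<t$, every $i$-component $D$ that meets $Z_{i+1}$, and every $(t+3)$-context with attachments in $N(D)$. If $D$ completes this context, choose a minimal completing subset of $D$ as a \emph{witness}. There are at most $t|Z_t|$ pairs $(i,D)$, and $k^{O(t)}$ contexts for each. Let $K$ be the union of $Z_t$ and all witnesses. The bounds on size and time follow.

\emph{Correctness.} Let $W$ complete $\Gamma$. Give weight $(k+1)^i$ to the vertices of $Z_i\setminus Z_{i-1}$, weight $(k+1)^{t+1}$ to those of $W\setminus Z_t$, and weight $0$ to those of $\Gamma$. Let $P$ be a $k$-path of minimum weight in $\Gamma+W$.

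We claim that for each $i<t$, every segment $R$ of $P$ in $W\setminus Z_i$ meets $Z_{i+1}$. Suppose that $R$ does not. It lies in an $i$-component, so its trace was among the contexts used to build $Z_{i+1}$. The segment completes this trace and avoids all sets chosen for it. Therefore $k$ sets were chosen. One of them, $A$, avoids the at most $k-1$ vertices of $P-R$. The exchange rule gives a $k$-path in $(P-R)+A$. It loses weight at least $(k+1)^{i+2}$ and gains at most $k(k+1)^{i+1}$, a contradiction.

Hence the number of segments of $P$ in $W\setminus Z_i$ is at most $|V(P)\cap(Z_{i+1}\setminus Z_i)|$. These numbers sum to at most $k$. So for some $i<t$ there are at most $k/t\le t$ segments. Let $D_1,\dots,D_r$ be the $i$-components that contain them. By the claim, each $D_j$ meets $Z_{i+1}$.

Starting from $P_0=P$, we build $k$-paths $P_1,\dots,P_r$ in $\Gamma+W$. We maintain that every vertex of $P_{j-1}$ in $D_j\cup\dots\cup D_r$, and every edge of $P_{j-1}$ incident to this set, belongs to $P$. A segment of $P_{j-1}$ in $D_j$ that contains no end of $P_{j-1}$ is then a whole segment of $P$. So $P_{j-1}$ has at most $t+2$ segments in $D_j$. If it has none, put $P_j=P_{j-1}$. Otherwise their trace is a $(t+3)$-context completed by $D_j$, and so it has a witness $A\subseteq D_j$. Let $P_j$ be a $k$-path in $(P_{j-1}-D_j)+A$. No edge joins different $i$-components, so the invariant is preserved.

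Every vertex of $P_r$ in $W$ lies in $Z_i$ or in a witness. Thus $K$ completes $\Gamma$.
\end{proof}

\subsection{Dynamically Maintaining the Kernels}
\begin{lemma}\label{promise}
Under the promise that $G$ never has an $\ell$-path, we can process each update, and then find a $k$-path in the component of a given vertex if there is one, in small worst case time with a small number of oracle calls on small graphs.
\end{lemma}
\begin{proof}
We run the data structure of Theorem~\ref{structure} and also store:
\begin{itemize}
\item for each $x$, a set $K_x$ that represents $C_x$ and obeys the size bound of Lemma~\ref{kernel};
\item along with each list $L(Q)$, and for each simple context $\gamma$ with attachments in $Q$, the list $L(Q,\gamma)$ of those $y\in L(Q)$ for which $C_y$ completes $\gamma$.
\end{itemize}
Initially $K_x=\{x\}$ and there are no lists. Let $U$ be the set returned by an update. For $y\notin U$, the set $C_y$ and its incident edges are unchanged, so the data of $y$ remain valid. We remove the vertices of $U$ from the lists $L(Q,\gamma)$, and then process them from the bottom up in the new forest.

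Consider $x\in U$. For each simple context $\gamma$ with attachments in $\up(x)\cup\{x\}$, let $Q_\gamma$ consist of $x$ and these attachments. The list $L(Q_\gamma,\gamma)$ concerns only proper descendants of $x$, so it is up to date. Let $Y_\gamma$ be its first $kh$ entries, or the whole list if it is shorter. Define the small set
\[W=\{x\}\cup\bigcup_\gamma\bigcup_{y\in Y_\gamma}K_y.\]

We claim that $W$ represents $C_x$. Let $C_x$ complete $\Gamma$, and choose an inclusion-minimal $A\subseteq C_x\setminus W$ such that $W\cup A$ completes $\Gamma$. Suppose that $A$ is non-empty. Then it meets $C_y$ for some child $y$ of $x$.

If $K_y\subseteq W$, consider the context $\Gamma+((W\cup A)\setminus C_y)$ for $C_y$. It is completed by $C_y$, and hence by $K_y$. So $W\cup(A\setminus C_y)$ completes $\Gamma$, contrary to minimality.

Otherwise $y$ is in no set $Y_\gamma$. Let $P$ be a $k$-path in $\Gamma+(W\cup A)$. By minimality it contains $A$. Let $R$ be a segment of $P$ in $C_y$ that meets $A$, and let $\gamma$ be its trace. The attachments of $\gamma$ lie in $\up(y)\subseteq\up(x)\cup\{x\}$, and $y\in L(Q_\gamma,\gamma)$. Since $y\notin Y_\gamma$, we have $|Y_\gamma|=kh$. By Lemma~\ref{depth}, some $k$ members of $Y_\gamma$ have the same depth, and so have disjoint subtrees. For one of them, $y'$, the set $C_{y'}$ avoids $P-R$. As $K_{y'}\subseteq W$ completes $\gamma$, the exchange rule shows that $W\cup(A\setminus V(R))$ completes $\Gamma$. This again contradicts minimality, and the claim is proved.

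Let $K_x$ be the output of Lemma~\ref{kernel} on $G[W\cup\up(x)]$ with $S=\up(x)$. The edges of this graph can be read from the sets $\up(\cdot)$. A context for $C_x$ contains no neighbor of $W$ outside $\up(x)$, so $K_x$ represents $C_x$. We now test which simple contexts with attachments in $\up(x)$ are completed by $K_x$, and insert $x$ into the corresponding lists.

To search the component of a vertex, climb to its root $x$. Applying the definition of representation to the empty context, $G[C_x]$ has a $k$-path if and only if the small graph $G[K_x]$ has one. We extract the path by discarding edges one at a time, with an oracle call for each.
\end{proof}

\subsection{Removing the Promise}
\begin{proof}[Proof of Theorem~\ref{main}]
We partition the edges of the input graph into a family $\mathcal F$ of edge-disjoint $k$-paths and a graph $G'$ with no $k$-path. We store $G'$ using Lemma~\ref{promise}, and each edge of a path in $\mathcal F$ points to that path. The input graph has a $k$-path exactly when $\mathcal F$ is non-empty. This gives the stated query times.

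To insert an edge $e$, add it to $G'$. Paths in $G'$ now have at most $2k-2$ vertices, so the promise holds. Search the component of $e$ for a $k$-path. If one is found, it contains $e$. We add it to $\mathcal F$ and delete its edges from $G'$, after which $G'$ again has no $k$-path.

To delete an edge of $G'$, simply delete it. To delete an edge of a path in $\mathcal F$, remove that path from $\mathcal F$ and insert its other $k-2$ edges as above. Either kind of update causes at most $k^2$ updates to $G'$.

So an update takes small time and makes at most $M$ oracle calls, on graphs with at most $M$ vertices, for some small $M\ge4k$. Answering the calls with $\mathcal A$ costs $T(k)M^{O(1)}$ time. This proves the deterministic case.

Now let $\mathcal A$ be randomized. If $\log_2n<M^2$, we answer each call by a majority vote over $O(cM^2)$ fresh runs of $\mathcal A$. A call then errs with probability at most $2^{-(c+1)M^2}\le n^{-c}/M$, whatever happened before. If $\log_2n\ge M^2$, we do not use $\mathcal A$ at all. During initialization we tabulate the answers for all graphs on $M$ labeled vertices. There are at most $2^{M^2/2}\le\sqrt n$ of them, and brute force takes $O(M^{k+2})\le O(\sqrt n)$ time for each. A call, padded with isolated vertices, then takes $O(M^2)$ time. In both cases the update time is as claimed.
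\end{proof}

Corollary~\ref{numbers} follows, since $1.657^k\cdot\sm=O(1.66^k)$. For Corollary~\ref{turing}, let $M'$ be a small bound on the time per update in the proof above, not counting the time taken by the oracle. If the input has at most $M'$ vertices, give it to the oracle directly. Otherwise insert its edges one at a time, which takes polynomial time.

\section{Conclusion}\label{conclusion}
The static and dynamic versions of {\sc Undirected $k$-Path} have the same dependence on $k$ up to a factor $\sm$, even for worst case updates that are independent of $n$. Two questions remain.

First, can the overhead be made polynomial in $k$? We lose a factor $\sm$ both in the depth of the forest and in the size of the kernels. A black-box reduction with polynomial overhead would give a polynomial Turing kernel for {\sc $k$-Path}, by the argument for Corollary~\ref{turing}. To our knowledge the existence of such a kernel is still open~\cite{JPW}.

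Second, is there a similar reduction for {\sc Feedback Vertex Set}? The best amortized update time that we know of is $2^{O(k)}\log n$~\cite{K25}. Its obstructions can be arbitrarily large, so our packing argument does not apply.

\begin{thebibliography}{99}
\bibitem{After} After ETH: Subexponential parameterized algorithms for undirected paths and cycles. Preprint, arXiv:2612.13406, 2026.
\bibitem{AMV} J.~Alman, M.~Mnich, and V.~Vassilevska Williams. Dynamic parameterized problems and algorithms. ICALP 2017. arXiv:1707.00362.
\bibitem{BD} P.~Bellenbaum and R.~Diestel. Two short proofs concerning tree-decompositions. \emph{Combin. Probab. Comput.} 11, 2002.
\bibitem{BHKK} A.~Bj\"orklund, T.~Husfeldt, P.~Kaski, and M.~Koivisto. Narrow sieves for parameterized paths and packings. \emph{J. Comput. Syst. Sci.} 87, 2017.
\bibitem{BDFH} H.~L. Bodlaender, R.~G. Downey, M.~R. Fellows, and D.~Hermelin. On problems without polynomial kernels. \emph{J. Comput. Syst. Sci.} 75, 2009.
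\bibitem{Chen} J.~Chen, W.~Czerwi\'nski, Y.~Disser, A.~E. Feldmann, D.~Hermelin, W.~Nadara, Ma.~Pilipczuk, Mi.~Pilipczuk, M.~Sorge, B.~Wr\'oblewski, and A.~Zych-Pawlewicz. Efficient fully dynamic elimination forests with applications to detecting long paths and cycles. SODA 2021. arXiv:2006.00571.
\bibitem{Detours} D.~Dadush, Mi.~Pilipczuk, A.~Reinald, M.~Soko{\l}owski, and M.~W{\l}odarczyk. Dynamic detours. arXiv:2605.03225, 2026.
\bibitem{DKT} Z.~Dvo\v{r}\'ak, M.~Kupec, and V.~T\r{u}ma. A dynamic data structure for MSO properties in graphs with bounded tree-depth. ESA 2014.
\bibitem{EGIS} D.~Eppstein, Z.~Galil, G.~F. Italiano, and T.~H. Spencer. Separator based sparsification I: Planarity testing and minimum spanning trees. \emph{J. Comput. Syst. Sci.} 52, 1996.
\bibitem{Ladder} T.~Huynh, G.~Joret, P.~Micek, M.~T. Seweryn, and P.~Wollan. Excluding a ladder. \emph{Combinatorica} 42, 2022.
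\bibitem{JPW} B.~M.~P. Jansen, Ma.~Pilipczuk, and M.~Wrochna. Turing kernelization for finding long paths in graph classes excluding a topological minor. \emph{Algorithmica} 81, 2019. arXiv:1707.01797.
\bibitem{K21} T.~Korhonen. A single-exponential time 2-approximation algorithm for treewidth. FOCS 2021.
\bibitem{K25} T.~Korhonen. Dynamic treewidth in logarithmic time. FOCS 2025. arXiv:2504.02790.
\bibitem{Ned} J.~Nederlof. Weighted $k$-Path and other problems in almost $O^*(2^k)$ deterministic time via dynamic representative sets. FOCS 2025. arXiv:2512.08583.
\bibitem{PS} A.~Parra and P.~Scheffler. Characterizations and algorithmic applications of chordal graph embeddings. \emph{Discrete Appl. Math.} 79, 1997.
\bibitem{RTL} D.~J. Rose, R.~E. Tarjan, and G.~S. Lueker. Algorithmic aspects of vertex elimination on graphs. \emph{SIAM J. Comput.} 5, 1976.
\bibitem{Thomas} R.~Thomas. A Menger-like property of tree-width: the finite case. \emph{J. Combin. Theory Ser. B} 48, 1990.
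\end{thebibliography}

\end{document}
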